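\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\ho}{\mathcal H^1}
\newcommand{\Lt}{\mathcal L^2}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ve}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\wstar}{\stackrel{*}\rightharpoonup}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A nonlocal limit for fracture with unilateral contact]{Phase-field approximation of planar fracture with unilateral contact: a nonlocal $\Gamma$-limit}
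\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\Gamma$-limit of the phase-field fracture energy of Amor, Marigo and Maurini in dimension two, with no a priori bound on the displacement. Under a uniform $L^\infty$ bound the limit is known to be the Griffith energy with a non-interpenetration constraint. Without the bound it is nonlocal: crack lips may overlap, provided the lost area is carried to open cracks along a network of channels. A channel costs as much as one crack if the residual stiffness satisfies $\eta_\ve\ll\ve^3$, and as much as two if $\ve^3\ll\eta_\ve\ll\ve$. In the second case the limit is the lower semicontinuous envelope of the constrained Griffith energy. In the first case the minimum values converge to a number that can be strictly smaller than the infimum of that energy.
\end{abstract}

\maketitle
\tableofcontents

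\section{Introduction}

Variational models of brittle fracture \cite{FM} assign to a displacement $u$ its elastic energy plus the size of the crack, which is identified with the jump set $J_u$. Such an energy does not distinguish a crack that opens from one whose lips pass through each other. For small strains the second behaviour is ruled out by the \emph{non-interpenetration} condition $[u]\cdot\nu_u\ge0$, where $[u]$ is the jump and $\nu_u$ the normal to $J_u$.

We consider a planar body with a displacement $u_0\in H^1(\Omega;\R^2)$ prescribed on its whole boundary. The set $\Omega\subset\R^2$ is open, bounded, Lipschitz and star-shaped, in the sense that
\begin{equation}\label{star}
\lambda\ol\Omega\subset\Omega\qquad\text{for }\lambda\in(0,1).
\end{equation}
We write $\bar u$ for $u-u_0$ extended by zero, so that $J_{\bar u}\subset\ol\Omega$ includes the debonded part of the boundary. The isotropic elastic energy density is $f=f^++f^-$, with
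\[
f^+(\xi)=\lambda_1|\xi_D|^2+\lambda_2(\tr^+\xi)^2,\qquad f^-(\xi)=\lambda_2(\tr^-\xi)^2,\qquad \lambda_1,\lambda_2>0,
\]
where $\xi_D$ is the deviatoric part of $\xi$ and $\tr^\pm\xi$ are the positive and negative parts of its trace. The Griffith energy with contact is
\begin{equation}\tag{G}
G(u):=\int_\Omega f(e(u))\dx+\ho(J_{\bar u})\qquad\text{if }\bar u\in SBD^2\text{ and }[\bar u]\cdot\nu_{\bar u}\ge0\ \ \ho\text{-a.e.},
\end{equation}
and $G(u):=+\infty$ otherwise.

In computations the crack is replaced by a phase field $v$ of Ambrosio--Tortorelli type \cite{AT,BFM}. A standard way to account for contact, due to Amor, Marigo and Maurini \cite{AMM}, is to leave the energy of compression undegraded:
\begin{equation}\tag{G$_\ve$}\label{Ge}
D_\ve(u,v):=\int_\Omega\Big[(v^2+\eta_\ve)f^+(e(u))+f^-(e(u))+\frac{(1-v)^2}{4\ve}+\ve|\nabla v|^2\Big]\dx
\end{equation}
if $u-u_0\in H^1_0(\Omega;\R^2)$, $1-v\in H^1_0(\Omega)$ and $0\le v\le1$, and $D_\ve:=+\infty$ otherwise. Here $\eta_\ve\ge0$ is the \emph{residual stiffness}.

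When all of $f$ is degraded and $\eta_\ve\ll\ve$, the $\Gamma$-limit is the unconstrained Griffith energy. This was proved under an $L^\infty$ bound on $u$ in \cite{Cha}, for square integrable $u$ in \cite{Iur}, and without any bound in \cite{CC19}. In the last setting the topology is that of convergence in measure, since the energy controls no Lebesgue norm of $u$.

For \eqref{Ge}, Chambolle, Conti and Francfort \cite{CCF18} obtained the Griffith energy with contact as the $\Gamma$-limit in the plane. They work without boundary conditions and impose $\|u\|_\infty\le M$ on all competitors, and they leave open how to remove this bound. The discrete approximation in \cite{CSS} needs it too. Chambolle and Crismale \cite{CC21}, extending \cite{FI}, studied the larger residual stiffness $\eta_\ve\sim\ve$ on part of the strain, which produces a cohesive energy and requires no bound. They also point to non-interpenetration as an obstacle.

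In this work we remove the bound for \eqref{Ge} and find that the limit changes. Fully damaged material behaves like a fluid that resists only compression, so it can be squeezed out of one crack and into another. To describe the outcome, we associate with $w\in SBD^2$ its \emph{opening measure}
\[
g_w:=[w]\cdot\nu_w\,\ho\mres J_w .
\]
By a \emph{continuum} we mean a compact connected set with more than one point.

\begin{definition}\label{def}
Let $K\subset\ol\Omega$ be a Borel set with $\ho(K)<\infty$. A \emph{channel} of $K$ is a continuum $C$ with $\ho(C\sm K)=0$ that is maximal for inclusion. We say that $K$ \emph{drains} a real measure $g$ if
\[
g(C)\ge0\ \text{ for every channel }C,\qquad g\ge0\ \text{ outside the union of the channels.}
\]
For $u\in GSBD^2(\Omega)$, let $\mathcal K(u)$ be the family of sets $K$ that drain $g_w$ for some bounded function
\[
w=\bar u-\sum_j a_j\chi_{P_j}.
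\]
Here the $a_j$ are infinitesimal rigid motions, and the $P_j\subset\Omega$ are countably many disjoint sets of finite perimeter with $\ho(\partial^*P_j\sm K)=0$.
\end{definition}

The channels of a finite union of arcs are its connected components. The rigid motions serve only to give a meaning to $g_{\bar u}(C)$ when the jump is not integrable. If $\bar u$ is bounded, then $K\in\mathcal K(u)$ exactly when $K$ drains $g_{\bar u}$ (Remark~\ref{rem:rigid}).

For $\theta\in\{1,2\}$ we set $S_\theta(J,K):=\ho(J\sm K)+\theta\,\ho(K)$ and
\begin{equation}\tag{F$_\theta$}
F_\theta(u):=\int_\Omega f(e(u))\dx+\inf_{K\in\mathcal K(u)}S_\theta(J_{\bar u},K)\qquad\text{for }u\in GSBD^2(\Omega),
\end{equation}
with $\inf\emptyset=+\infty$, and $F_\theta:=+\infty$ otherwise. As a function of $(u,v)$, $F_\theta$ is understood to be $+\infty$ unless $v=1$ a.e. Our main result is the following.

\begin{theorem}\label{main}
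Let $\Omega$ and $u_0$ be as above and let $\eta_\ve/\ve\to0$. With respect to convergence in measure,
\[
F_1\le\Gamma\text{-}\liminf_{\ve\to0}D_\ve\le\Gamma\text{-}\limsup_{\ve\to0}D_\ve\le F_2 .
\]
Moreover:
\begin{itemize}
\item[(i)] If $\eta_\ve/\ve^3\to0$, then $D_\ve$ $\Gamma$-converges to $F_1$. The minimum of $F_1$ is attained and $\inf D_\ve\to\min F_1$. Up to a subsequence and to piecewise rigid motions, quasi-minimisers of $D_\ve$ converge to a minimiser of $F_1$.
\item[(ii)] If $\eta_\ve/\ve^3\to\infty$, then $D_\ve$ $\Gamma$-converges to $F_2$.
\item[(iii)] $F_2$ is the lower semicontinuous envelope of $G$.
\end{itemize}
\end{theorem}

Both limits agree with $G$ where $G$ is finite. Elsewhere they contain a Steiner-type problem: the energy of two cracks can depend on the distance between them (Remark~\ref{rem:nonlocal}). In particular $G$ is not lower semicontinuous, and no choice of $\eta_\ve\ll\ve$ enforces non-interpenetration. The scaling of \cite{CC21,FI} is the smallest that does. Indeed, for $\eta_\ve\ge c\ve$ the sublevels of $D_\ve$ are bounded in $BD$, and the bound on $\Div^-u$ passes to the limit.

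The effect is also visible in the minimum values. For a square under large pure shear one has $\min F_1<\inf G$ (Proposition~\ref{gap}), so in regime (i), which includes $\eta_\ve=0$, the phase-field minima do not approximate the contact problem.

The exponent $3$ is that of Poiseuille flow. A unit flux through a damaged layer of width $\delta$ costs about $\eta_\ve\delta^{-3}$ per unit length, and the layer costs no more than a crack only if $\delta\ll\ve$. When this flow is too expensive, the flux is carried by a thin strip of sound material sliding between two cracks. Almi, Davoli and Friedrich \cite{ADF} had already observed that contact can be lost at the price of additional crack, in the linearisation of nonlinear models. A divergence constraint is used on purpose in \cite{CFM} to approximate the Steiner problem by phase fields.

For the lower bound we obtain the network as the jump set of a limit stream function. The sharp constants come from slicing. This requires control of the component of $u$ normal to the slices, which we derive from Friedrich's piecewise Korn inequality \cite{Fri}. For the upper bound the main step is a density result for pairs $(u,K)$. The approximations of \cite{Cri,CFI25} violate the inequalities in Definition~\ref{def}, and we restore them by opening the main cracks slightly and draining all errors into them.

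We do not identify the limit when $\eta_\ve\sim\ve^3$, and we do not prove compactness of quasi-minimisers in regime (ii). Mixed boundary conditions and the cohesive functional with contact proposed in \cite{CC21} are not treated.

\section{Notation and preliminary results}

We fix an open disc $B\supset\ol\Omega$ centred at the origin. By \eqref{star}, $A:=B\sm\ol\Omega$ is a connected Lipschitz domain. We write $|E|=\Lt(E)$, $\partial^*E$ for the reduced boundary, $\Phi_\#$ for the push-forward of measures, and $\nabla^\perp=(-\partial_2,\partial_1)$. For functions with jumps, $\nabla$ and $e$ denote the approximate gradient and its symmetric part, while $\Div$ is always distributional. The letter $c$ denotes constants that may change from line to line.

\medskip
\paragraph{\bf $GSBD$ functions.}
We refer to \cite{AFP} for $SBV$ and Caccioppoli partitions, and to \cite{DM} for $GSBD$. The spaces $SBD^2$ and $GSBD^2$ are defined by the further conditions $e(w)\in L^2$ and $\ho(J_w)<\infty$. Bounded functions in $GSBD^2$ belong to $SBD^2$, and
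\begin{equation}\label{div}
\Div w=\tr e(w)\,\Lt+g_w\qquad\text{for }w\in SBD^2 .
\end{equation}
A \emph{rigid motion} is an affine map $a$ with $e(a)=0$. It can be written as $a=\nabla^\perp\phi$ with $\phi$ a polynomial. A function is \emph{piecewise rigid} if it is a rigid motion on each piece of a Caccioppoli partition.

\begin{theorem}[{\cite[Theorem~2.1]{Fri}, see also \cite{FS}}]\label{korn}
Let $U\subset\R^2$ be a bounded Lipschitz domain. Every $w\in GSBD^2(U)$ can be written as $w=y+\sum_ja_j\chi_{P_j}$, with $(P_j)$ a Caccioppoli partition of $U$, $a_j$ rigid motions, $y\in SBV(U;\R^2)$, and
\[
\|y\|_{L^\infty}+\|\nabla y\|_{L^1}\le c\,\|e(w)\|_{L^2},\qquad\sum_j\ho(\partial^*P_j)\le c\,(1+\ho(J_w)),
\]
where $c$ depends only on $U$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{CC23}}]\label{comp}
Let $w_k\in GSBD^2(B)$ with $\|e(w_k)\|_{L^2}+\ho(J_{w_k})$ bounded. Along a subsequence there are a Caccioppoli partition $(Q_j)$ of $B$, with interfaces $\Sigma'=B\cap\bigcup_j\partial^*Q_j$, rigid motions $b^k_j$ with $|b_i^k-b_j^k|\to\infty$ a.e.\ for $i\ne j$, and $w\in GSBD^2(B)$, such that
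\[
w_k-\sum_jb^k_j\chi_{Q_j}\to w\ \text{ a.e.},\qquad e(w_k)\rightharpoonup e(w)\ \text{ in }L^2,\qquad\ho(J_w\cup\Sigma')\le\liminf_k\ho(J_{w_k}).
\]
\end{theorem}

\begin{lemma}\label{log}
If $w\in GSBD^2(B)$ and $\|e(w)\|_{L^2}+\ho(J_w)\le L$, then for every $M>0$
\[
\int_B\frac{|\nabla w|}{1+|w|}\dx\le c(L),\qquad\big\|\min\{|w|,M\}\big\|_{BV(B)}\le c(L,M).
\]
\end{lemma}

\begin{proof}
Decompose $w$ as in Theorem~\ref{korn}. On $P_j$ we have $|a_j|\le c(L)(1+|w|)$. If $\nabla a_j\ne0$, then $a_j$ vanishes at one point $x_j$ and $|\nabla a_j|/|a_j(x)|=\sqrt2/|x-x_j|$. By the isoperimetric inequality,
\[
\int_{P_j}\frac{|\nabla a_j|}{1+|w|}\dx\le c(L)\int_{P_j}\frac{\mathrm dx}{|x-x_j|}\le c(L)|P_j|^{1/2}\le c(L)\ho(\partial^*P_j).
\]
Summing over $j$ and adding $\|\nabla y\|_{L^1}$ gives the first bound. The second follows from the first by summing the total variations of the $SBV$ functions $\min\{|y+a_j|,M\}\chi_{P_j}$.
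\end{proof}

The next lemma removes short cracks without changing boundary values. It adapts the choice of a good circle from \cite{CFI17}.

\begin{lemma}\label{heal}
There are universal constants $\kappa\in(0,1)$ and $c$ with the following property. Let $Y$ be a finite union of continua with $\ho(Y\cap B_{3r})\le3\kappa r$. Then there is $R\in(r,2r)$ such that $Y\cap\partial B_R=\emptyset$ and, for every $w\in W^{1,\infty}(B_R\sm Y;\R^2)$, there is a Lipschitz function $\tilde w$ on $B_R$, equal to $w$ near $\partial B_R$, with
\[
\|e(\tilde w)\|_{L^2(B_R)}\le c\,\|e(w)\|_{L^2(B_R)}.
\]
\end{lemma}

\begin{proof}
Apply the weak maximal inequality to the image of $\ho\mres(Y\cap B_{3r})$ under $x\mapsto|x|$. This gives $R\in(r,2r)$ with
\[
\ho\big(Y\cap B_{3r}\cap\{\,\big||x|-R\big|<t\}\big)\le c\kappa t\qquad\text{for all }t>0 .
\]
A continuum has length at least $t$ in any small disc of radius $t$ centred on it. Hence $Y\cap\partial B_R=\emptyset$ if $\kappa$ is small.

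Take a Whitney covering of $B_R$ by open squares $Q_i$ of side $r_i$, with bounded overlap, and a partition of unity $\varphi_i$ supported in the concentric half squares, with $|\nabla\varphi_i|\le c/r_i$. Then $\ho(Y\cap Q_i)\le c\kappa r_i$. The Korn--Poincar\'e inequality of \cite{CCF16} gives rigid motions $a_i$ and sets $\omega_i$ with
\[
|\omega_i|\le c\,r_i\ho(Y\cap Q_i),\qquad\|w-a_i\|_{L^2(Q_i\sm\omega_i)}\le c\,r_i\|e(w)\|_{L^2(Q_i)}.
\]
If the supports of $\varphi_i$ and $\varphi_j$ meet and $\kappa$ is small, then $\omega_i\cup\omega_j$ covers at most half of $Q_i\cap Q_j$. Since $a_i-a_j$ is affine, $\|a_i-a_j\|_{L^2(Q_i\cup Q_j)}\le c\,r_i\|e(w)\|_{L^2(Q_i\cup Q_j)}$.

Put $w_i:=a_i$ for the finitely many $Q_i$ that meet $Y$, $w_i:=w$ for the others, and $\tilde w:=\sum_i\varphi_iw_i$. On the support of $\varphi_j$ write $e(\tilde w)=\sum_i\varphi_ie(w_i)+\sum_i\nabla\varphi_i\odot(w_i-a_j)$. The estimate follows by summing over $j$.
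\end{proof}

\paragraph{\bf Channels and stream functions.}
We use two classical facts \cite[Chapter~3]{Fal}. Continua of finite length are arcwise connected, and length is lower semicontinuous under Hausdorff convergence of continua (Go\l\k ab's theorem). Below, $K$ and $K'$ are as in Definition~\ref{def}.

\begin{lemma}\label{chan}
The channels of $K$ are pairwise disjoint, at most countably many, and contained in $\ol\Omega$. Every continuum $C$ with $\ho(C\sm K)=0$ lies in a channel. If $K$ drains $g$ and $K\subset K'$, then $K'$ drains $g$.
\end{lemma}

\begin{proof}
A nonempty relatively open subset of a continuum has positive length, and two channels that meet coincide by maximality. This gives the first assertion.

The continua that contain $C$ and lie in $K$ up to a null set form a family closed under finite unions. Take an increasing sequence $C_i$ in it with $\ho(C_i)$ tending to the supremum. By Go\l\k ab's theorem $\bigcup_iC_i$ and its closure have the same length. So this closure belongs to the family and has maximal length, and therefore it is a channel.

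Finally, each channel of $K'$ is a disjoint union of channels of $K$ and of a set on which $g\ge0$.
\end{proof}

\begin{lemma}\label{stream}
Let $\psi\in SBV(B)$ with $\ho(J_\psi\sm K)=0$, and assume that $\gamma:=\Div(\nabla^\perp\psi)$ is a finite measure. Then $K$ drains both $\gamma$ and $-\gamma$.
\end{lemma}

\begin{proof}
Let $T:=(\mathrm D^j\psi)^\perp$ be the rotated jump part of $\mathrm D\psi$. It is a finite vector measure concentrated on $K$, and $\Div T=-\gamma$. By Smirnov's decomposition theorem \cite[Theorem~C]{Smi} there is a finite measure $\pi$ on oriented simple rectifiable arcs $\ell$, with endpoints $\ell_0,\ell_1$, such that
\[
\Div T=\int(\delta_{\ell_0}-\delta_{\ell_1})\dd\pi(\ell),\qquad\int\ho\mres\ell\dd\pi(\ell)\le|T| .
\]
Thus $\ho(\ell\sm K)=0$ for $\pi$-a.e.\ $\ell$, and by Lemma~\ref{chan} both endpoints lie in one channel. Hence $\gamma(E)=0$ whenever $E$ is a channel or a Borel set disjoint from all channels.
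\end{proof}

\begin{remark}\label{rem:rigid}
Let $a=\nabla^\perp\phi$ be a rigid motion and let $P\subset\Omega$ have finite perimeter, with $\ho(\partial^*P\sm K)=0$. Lemma~\ref{stream} with $\psi=\phi\chi_P$ shows that $K$ drains $g_{w+a\chi_P}$ if and only if it drains $g_w$. The same holds for a bounded sum $\sum_ja_j\chi_{P_j}$ as in Definition~\ref{def}. Indeed $\sum_j\ho(\partial^*P_j)\le2\ho(K)$, so the sum converges in the $BD$ norm.
\end{remark}

\section{$\Gamma$-$\liminf$ inequality}

Fix $\ve_k\to0$ and write $D_k$, $\eta_k$ for $D_{\ve_k}$, $\eta_{\ve_k}$. We prove compactness and the two lower bounds together.

\begin{proposition}\label{liminf}
Assume that $D_k(u_k,v_k)$ has a finite limit. Then $v_k\to1$ in $L^2$, and along a subsequence there are $u\in GSBD^2(\Omega)$ and piecewise rigid functions $\rho_k$ such that
\[
u_k-\rho_k\to u\ \text{ in measure},\qquad F_1(u)\le\lim_kD_k(u_k,v_k).
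\]
If $u_k$ converges in measure, one can take $\rho_k=0$. If in addition $\eta_k/\ve_k^3\to\infty$, then $F_2(u)\le\lim_kD_k(u_k,v_k)$.
\end{proposition}

\begin{proof}
Let $\theta=2$ under the last set of assumptions and $\theta=1$ otherwise. We pass to subsequences without relabelling.

\smallskip
\emph{Step 1: compactness and bulk energy.}
Put $w_k:=\bar u_k$, extend $v_k$ by $1$, and let
\[
\mu_k:=\Big(\frac{(1-v_k)^2}{4\ve_k}+\ve_k|\nabla v_k|^2\Big)\Lt\wstar\mu .
\]
Clearly $v_k\to1$ in $L^2$. The density of $\mu_k$ is at least $(1-v_k)|\nabla v_k|$. So for each $s\in(0,1)$ the coarea formula gives $s_k\in(s/2,s)$ such that the sets $V_k^s:=B\cap\{v_k>s_k\}$ have bounded perimeter. Moreover $|B\sm V_k^s|\to0$. The functions $w_k\chi_{V_k^s}$ satisfy the hypothesis of Theorem~\ref{comp}.

Apply that theorem to $w_k\chi_{V_k}$, where $V_k:=V_k^{1/2}$, and put $\rho_k:=\sum_jb_j^k\chi_{Q_j}$. Since $w_k=0$ in $A$, only one $Q_j$ meets $A$ in positive measure, and we may take its rigid motions to be zero. The limit then has the form $\bar u$ with $u\in GSBD^2(\Omega)$. If $u_k$ converges in measure, the same argument gives $\rho_k=0$ and $\Sigma'=\emptyset$.

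We have $v_k\chi_{V_k}e(u_k)\rightharpoonup e(u)$ in $L^2(\Omega)$, and the elastic part of $D_k$ is at least $\int_{\Omega\cap V_k}f(v_ke(u_k))\dx$. By convexity its lower limit is at least $\int_\Omega f(e(u))\dx$. It remains to find, for each $\sigma>0$, a set $K\in\mathcal K(u)$ with
\begin{equation}\label{goal}
S_\theta(J_{\bar u},K)\le\mu(B)+4\sigma .
\end{equation}

Apply Theorem~\ref{korn} to $\bar u$ in $\Omega$ and absorb finitely many pieces into the bounded part. This gives $\bar u=w+r$, where $w$ is bounded and $r$ is a sum of rigid motions on disjoint subsets of $\Omega$ of total perimeter at most $\sigma$. On a common Caccioppoli partition $(P_j)$ of $B$ we can write
\[
\rho_k+r=\sum_j(\nabla^\perp\phi_j^k)\chi_{P_j},
\]
with $\phi_j^k$ polynomials that are zero on the piece containing $A$. Its interfaces $\Sigma$ satisfy $\ho(\Sigma\sm\Sigma')\le\sigma$. Note that $y_k:=w_k-\rho_k-r\to w$ in measure.

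\smallskip
\emph{Step 2: a stream function modulo $2\pi N$.}
The functions $\Div w_k$ have zero mean and their negative parts are bounded in $L^2$. Hence $\Div w_k\wstar m$ as measures. Since $\Div w_k\ge\chi_{V_k}\Div w_k-\chi_{B\sm V_k}\Div^-w_k$, we get
\begin{equation}\label{m}
m\ge\tr e(w)\,\Lt .
\end{equation}
Let $z_k:=\frac{x}{2\pi|x|^2}*\Div w_k$. The kernel belongs to $L^{3/2}_{\rm loc}$, so $z_k\to z$ in $L^{3/2}(B)$, and $\Div z=m$. The field $w_k-z_k$ is divergence free. Therefore
\[
w_k-z_k=\nabla^\perp\psi_k,\qquad\psi_k\in W^{1,3/2}(B),\quad\int_A\psi_k\dx=0,
\]
and $\psi_k$ converges in $W^{1,3/2}(A)$ to some $\psi_*$.

Let $M:=\|w\|_\infty$. By Lemma~\ref{log}, applied to $w_k\chi_{V_k}-\rho_k-r$, and by the coarea formula, there are $M_k\in(M+1,M+2)$ such that the sets $E_k:=V_k\cap\{|y_k|<M_k\}$ have bounded perimeter. Also $|B\sm E_k|\to0$. For a large $N$, to be chosen, define
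\[
\Psi_k:=\sum_j\chi_{E_k\cap P_j}\exp\big(\mathrm i(\psi_k-\phi_j^k)/N\big)\in SBV(B;\mathbb C).
\]
The jump sets of $\Psi_k$ have bounded length, and $\nabla^\perp\Psi_k=\frac{\mathrm i}{N}\Psi_k(y_k-z_k)$ is bounded in $L^{3/2}$. By Ambrosio's compactness theorem \cite[Theorems~4.7 and 4.8]{AFP}, $\Psi_k\to\Psi$ in $L^1$, where $\Psi\in SBV(B;\mathbb C)$ has a jump set of finite length and
\[
|\Psi|=1,\qquad\nabla^\perp\Psi=\tfrac{\mathrm i}{N}\Psi\,(w-z),\qquad\Psi=e^{\mathrm i\psi_*/N}\ \text{ in }A .
\]

\smallskip
\emph{Step 3: the network.}
We lift $\Psi$ along a cut chosen by averaging, in the spirit of \cite{DI}. By the coarea formula there is $t\in(-\frac12,\frac12)$ such that $E:=\{\operatorname{Re}\Psi>t\}$ has finite perimeter and
\[
\ho(B\cap\partial^*E\sm J_\Psi)\le\|w-z\|_{L^1(B)}/N .
\]
Let $\psi':=N\arg\Psi$, with the argument taken in $(-\pi,\pi)$ on $E$ and in $(0,2\pi)$ on $B\sm E$. Then $\psi'=\psi_*$ on $A\cap\{|\psi_*|<N\}$. Put $\psi:=\psi'$ in $\Omega$ and $\psi:=\psi_*$ in $A$. We have $\psi\in SBV(B)$ and $\nabla^\perp\psi=w-z$. Up to null sets, $J_\psi\subset\ol\Omega$ and
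\[
J_\psi\subset J_\Psi\cup\partial^*E\cup\big(\partial\Omega\cap\{|\psi_*|\ge N\}\big).
\]
Since $w$, $z$ and $\psi_*$ do not depend on $N$, we can choose $N$ so that $\ho(J_\psi\sm J_\Psi)\le\sigma$.

By \eqref{div} and \eqref{m}, $\Div(\nabla^\perp\psi)=\Div w-m\le g_w$. Lemma~\ref{stream} therefore gives
\[
K:=(J_\Psi\cup J_\psi\cup\Sigma)\cap\ol\Omega\in\mathcal K(u).
\]
With $K_0:=J_\Psi\sm\Sigma$ we have $\ho(K\sm(K_0\cup\Sigma'))\le2\sigma$, and $\Sigma'=\emptyset$ when $\theta=2$. So \eqref{goal} follows from the two inequalities
\begin{equation}\label{dens}
\mu\ge\ho\mres(J_{\bar u}\cup\Sigma'),\qquad\mu\ge\theta\,\ho\mres K_0 .
\end{equation}

\smallskip
\emph{Step 4: reduction to lines.}
Fix $s\in(0,1)$, a unit vector $\xi$ and an open disc $U\Subset B$. The functions
\[
R_k:=v_k^2|e(w_k)|^2+\eta_k|\nabla w_k|^2+\chi_{\{v_k>s\}}\frac{|\nabla y_k|}{1+|y_k|}
\]
are bounded in $L^1(B)$. For the second term this is Korn's inequality in $H^1_0$. For the third it is Lemma~\ref{log} applied to $w_k\chi_{V_k^s}-\rho_k-r$.

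Along a subsequence, on a.e.\ line $\ell$ parallel to $\xi$ we have $y_k\to w$, $\chi_{E_k}\to1$ and $\Psi_k\to\Psi$ a.e., and $z_k\to z$ in $L^1$. On a.e.\ such line, the partitions $(P_j)$ and $(Q_j)$ consist of finitely many intervals with interior endpoints at $\Sigma$ and $\Sigma'$ respectively, and the jumps of $\Psi$ and of $\bar u\cdot\xi$ are those of their restrictions.

Let $\mu_k^\ell$ be the measure on $\ell\cap U$ with the same density as $\mu_k$. For $\tau>0$ put
\[
\Lambda(\ell):=\liminf_k\Big(\mu_k^\ell(U)+\tau\int_{\ell\cap U}R_k\Big).
\]
By Fatou's lemma, the integral of $\Lambda$ over the lines is at most $\mu(\ol U)+c\tau$. Fix $\ell$ with $\Lambda(\ell)<\infty$, and a subsequence realising the lower limit along which $\mu_k^\ell\wstar\mu^\ell$. We claim that, for all but countably many $\xi$ and for a.e.\ $\ell$, every $x\in\ell\cap U$ satisfies
\begin{equation}\label{atom}
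\mu^\ell(\{x\})\ge(1-s)^2\ \text{ if }x\in J_{\bar u}\cup\Sigma',\qquad\mu^\ell(\{x\})\ge\theta(1-s)^2\ \text{ if }x\in K_0 .
\end{equation}
Assume this. Integrating over the lines and letting $\tau\to0$ and $s\to0$, we obtain $\mu(\ol U)\ge\theta\int_{K_0\cap U}|\nu\cdot\xi|\dd\ho$, and the analogous bound for $J_{\bar u}\cup\Sigma'$. Differentiation of measures then gives \eqref{dens}.

\smallskip
\emph{Step 5: proof of \eqref{atom}.}
On the line, a passage of $v_k$ from a value $1-o(1)$ down to $s$ and back costs at least $(1-s)^2-o(1)$. Moreover, on any interval of length $\gg\ve_k$ the supremum of $v_k$ tends to $1$. Hence, along a subsequence and for a small interval $I\subset\ell$ centred at $x$:
\begin{itemize}
\item[(a)] if $\mu^\ell(\{x\})<(1-s)^2$, then $v_k>s$ on $I$;
\item[(b)] if $\mu^\ell(\{x\})<2(1-s)^2$, then $v_k>s$ on $I\sm I_k$, where $I_k$ is an interval of length at most $c\ve_k$.
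\end{itemize}
In (a) we put $I_k=\emptyset$. In (b), after shrinking $I$, we may assume that $I_k$ is empty or converges to $x$.

Suppose first that $x\in J_{\bar u}\cup\Sigma'$ and that the hypothesis of (a) holds. Then $w_k\cdot\xi$ is bounded in $H^1(I)$ up to constants. The function $\rho_k\cdot\xi$ is constant on each side of $x$, and $(w_k-\rho_k)\cdot\xi\to\bar u\cdot\xi$. So the jump of $\rho_k\cdot\xi$ at $x$ converges to $-[\bar u](x)\cdot\xi$.

If $x\notin\Sigma'$, this says that $[\bar u](x)\cdot\xi=0$. If $x$ separates $Q_i$ from $Q_j$, it says that $b_{ij}(x)\cdot\xi=0$, where $b_{ij}\ne0$ is the limit of the normalised differences $b_i^k-b_j^k$ along a subsequence fixed in advance. For all but countably many $\xi$, both situations occur only on a null set of lines. This proves the first inequality in \eqref{atom}.

Suppose now that $x\in K_0$ and $\mu^\ell(\{x\})<\theta(1-s)^2$. Since $x\notin\Sigma$, we may assume that $I$ lies in a single $P_j$. On each of the at most two components of $I\sm I_k$, the variation of $\log(1+|y_k|)$ is bounded by $\int_IR_k$. Each component contains a fixed interval on which $y_k\to w$ a.e. Hence $y_k$ is uniformly bounded on $I\sm I_k$.

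The interval $I_k$ is present only if $\theta=2$. In that case $w_k-y_k$ is a fixed affine function on $I$, so $\int_I|y_k'|^2\le c/\eta_k$ and
\[
\int_{I_k}|y_k|\le c\,\ve_k\Big(1+\sqrt{\ve_k/\eta_k}\Big)\longrightarrow0 .
\]
In both cases $y_k\to w$ in $L^1(I)$. Since $\nabla^\perp(\psi_k-\phi_j^k)=y_k-z_k$ on $I$, the functions $\psi_k-\phi_j^k$ converge uniformly on $I$ up to additive constants. So $\Psi$ is continuous on $I$, which contradicts $x\in J_\Psi$.
\end{proof}

\section{$\Gamma$-$\limsup$ inequality}

We first reduce to polygonal cracks and networks, and then construct the flow explicitly. The starting point is the following combination of two known density results.

\begin{theorem}[\cite{Cri,CFI25}]\label{approx}
Let $w\in SBD^2(\R^2)$ have compact support in an open set $\Omega'$. There are functions $w_k$, compactly supported in $\Omega'$ and polynomial on each triangle of a finite triangulation, and bi-Lipschitz maps $\Phi_k\colon\R^2\to\R^2$ tending to the identity in $W^{1,\infty}$, such that $w_k\to w$ in $L^1$, $e(w_k)\to e(w)$ in $L^2$, and
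\[
\ho\big(J_{w_k}\sm\Phi_k(J_w)\big)\to0,\qquad\big|g_{w_k}-(\Phi_k)_\#g_w\big|(\R^2)\to0 .
\]
\end{theorem}

Indeed, by \cite[Theorem~1.1]{Cri} the function $w$ is a limit of bounded $SBV^2$ functions in the $BD$ norm, with the strains converging in $L^2$ and the symmetric difference of the jump sets tending to zero in length. By \cite[Theorem~1.1]{CFI25}, with $p=2$ and $g_0(t)=t$, each of these is a limit of piecewise affine functions in the following sense. The functions converge in $L^1$ and their gradients in $L^2$. After composition with maps $\Phi_k$ as above, the jump sets converge in length and the jumps $[\,\cdot\,]\otimes\nu$ converge in $L^1(\ho)$. After each approximation we multiply by a piecewise affine cut-off function. This does not affect the convergence of the strains, because $BD\subset L^2$ in the plane.

We call $(w,J,K)$ a \emph{polygonal triple} if $J,K\subset\Omega$ are finite unions of closed segments, $w\in W^{1,\infty}(\R^2\sm J;\R^2)$ has compact support in $\Omega$, and $K$ drains $g_w$.

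\begin{proposition}\label{density}
Let $\theta\in\{1,2\}$, let $w\in SBD^2(\R^2)$ vanish outside $\Omega$, and let $K$ drain $g_w$. There are polygonal triples $(w^h,J^h,K^h)$ such that $w^h\to w$ in measure, $e(w^h)\to e(w)$ in $L^2$, and
\[
\limsup_{h\to\infty}S_\theta(J^h,K^h)\le S_\theta(J_w,K).
\]
\end{proposition}

\begin{proof}
We may replace $K$ by the union of those channels $C_1,C_2,\dots$ that meet $J_w$ in positive length. This set still drains $g_w$, and $S_\theta$ does not increase. Passing to $w(\cdot/\lambda)$ and $\lambda K$, with $\lambda<1$ close to $1$, we may also assume by \eqref{star} that $K$ and the support of $w$ are compactly contained in $\Omega$. Fix $\sigma>0$, so small that the constructions below stay inside $\Omega$.

\smallskip
\emph{Step 1: opening the main cracks.}
Choose $m$ with $\sum_{j>m}\ho(C_j)\le\sigma$, and put $K^*:=C_1\cup\dots\cup C_m$. Choose a finite union $\Gamma$ of disjoint compact $C^1$ arcs, each a piece of a graph of slope at most $1$, such that $\ho(\Gamma\triangle J_w)\le\sigma$ and $\Gamma$ meets each of $C_1,\dots,C_m$.

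For each arc, in the coordinates in which it is a graph, take the field $\zeta e_2$ above the graph and $0$ below. Here $\zeta\ge0$ is a smooth cut-off function equal to $1$ on the arc and supported close to it. A small multiple $y$ of the sum of these fields satisfies, for some $\tau>0$,
\[
\|y\|_\infty+\|e(y)\|_{L^2}+\ho(J_y\sm\Gamma)\le2\sigma,\qquad g_y\ge\tau\,\ho\mres\Gamma .
\]

Apply Theorem~\ref{approx} to $w+y$. Up to null sets, $J_{w_k}$ and its part where $[w_k]\cdot\nu<0$ are finite unions of closed segments, which we call $J_k$ and $Z_k$. Put
\[
\Gamma_k:=\Phi_k(\Gamma),\qquad K_k:=Z_k\cup\Phi_k(C_1\cup\dots\cup C_k),\qquad\gamma_j:=(\Phi_k)_\#(g_w\mres C_j).
\]
Each $\gamma_j$ has nonnegative total mass. For large $k$,
\begin{equation}\label{slack}
g_{w_k}\ge\sum_{j\le k}\gamma_j+\frac\tau2\,\ho\mres\Gamma_k-\beta_k ,
\end{equation}
where
\[
\beta_k:=\big|g_{w_k}-(\Phi_k)_\#g_{w+y}\big|+\sum_{j>k}|\gamma_j|
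\]
has no atoms and has mass tending to zero. On $Z_k\cap\Gamma_k\sm\Phi_k(K)$, inequality \eqref{slack} gives $\beta_k\ge\frac\tau2\ho$, so the length of this set tends to zero. Consequently, for large $k$,
\begin{equation}\label{small}
\ho(J_k\sm\Gamma_k)+\ho\big(K_k\sm\Phi_k(K^*)\big)\le c\sigma,\qquad\ho\big(J_k\sm\Phi_k(K^*)\big)\le\ho(J_w\sm K)+c\sigma .
\end{equation}
Here and below $c$ is independent of $\sigma$ and $k$.

\smallskip
\emph{Step 2: healing or attaching the other cracks.}
The set $X:=J_k\cup K_k\cup\Gamma_k$ is a finite union of continua. Let $M$ be the union of its components that meet $\Gamma_k$, and $Y:=X\sm M$. Since $\Phi_k(K^*)\subset M$, \eqref{small} gives $\ho(Y)\le c\sigma$.

For $x\in Y$, let $r_x$ be the largest $r$ with $\ho(Y\cap\ol B_r(x))\ge\kappa r$. These radii are bounded away from zero. Lemma~\ref{heal} gives a closed disc centred at $x$, of radius in $(r_x,2r_x)$, whose boundary misses $Y$. By Besicovitch's theorem, finitely many of these discs cover $Y$, and they split into a universally bounded number of disjoint families. Their radii add up to at most $c\,\ho(Y)\le c\sigma$. Each component of $Y$ lies inside one of them.

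Apply Lemma~\ref{heal} in all the selected discs that miss $M$, one family after the other. Call $w'$ the resulting function, and let $X'$ be $X$ minus the components of $Y$ contained in those discs. Then $w'\in W^{1,\infty}(\R^2\sm(J_k\cap X'))$ and $g_{w'}=g_{w_k}\mres X'$. Hence \eqref{slack} holds for $w'$, with the sum restricted to those $j$ for which $\Phi_k(C_j)\subset X'$.

Enclose each remaining disc in a closed square with sides parallel to the axes. Whenever two squares meet, replace them by a square that contains both and whose side is at most the sum of their sides. We end with disjoint closed squares $Q_i$ of total perimeter at most $c\sigma$. Each of them meets $M$, and together they cover $X'\sm M$.

Every component of $(K_k\cap X')\cup\bigcup_iQ_i$ meets $M$. Join each one that misses $\Gamma_k$ to $\Gamma_k$ by an arc in $M$, stopped when it first reaches $\Gamma_k$. Except for their endpoints, these arcs lie in $K_k\cup(J_k\sm\Gamma_k)$. Let $L$ be the union of $K_k\cap X'$, the solid squares and these arcs. It is compact and has finitely many components, all of which meet $\Gamma_k$. Moreover $g_{w'}\ge0$ outside $L$, and
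\begin{equation}\label{Llength}
\ho\Big(L\sm\bigcup_iQ_i\Big)\le\ho(K)+c\sigma .
\end{equation}

\smallskip
\emph{Step 3: absorbing the error $\beta_k$.}
For each component $C$ of $L$ pick $x_C\in C\cap\Gamma_k$, and define on $\Gamma_k$ the measure
\[
\beta':=\sum_C\beta_k(C)\,\delta_{x_C}+\beta_k\mres(\Gamma_k\sm L).
\]
Its mass is at most that of $\beta_k$. Subdivide each arc of $\Gamma_k$ dyadically by length, and consider the maximal dyadic subarcs $I$ with $\beta'(I)>\frac\tau4\ho(I)$. For large $k$ no whole arc has this property. So these subarcs are disjoint, cover the atoms of $\beta'$, and satisfy
\[
\beta'(I)\le\frac\tau2\ho(I),\qquad\sum_I\ho(I)\le\frac4\tau\beta_k(\R^2)\le\sigma .
\]
We now fix such a large $k$. Keep the finitely many subarcs that contain an atom, and let $L'$ be the union of $L$ and their closures. For a component $C'$ of $L'$, summing over the subarcs that were kept,
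\[
\beta_k(C')\le\sum_{I\subset C'}\beta'(I)\le\frac\tau2\,\ho(\Gamma_k\cap C').
\]
Each set $\Phi_k(C_j)\subset X'$ with $j\le k$ is either contained in $C'$ or disjoint from it. Hence \eqref{slack} gives $g_{w'}(C')\ge0$.

\smallskip
\emph{Step 4: emptying the squares.}
Define $w''$ by replacing $w'$ in each $Q_i$ with $\frac12d_ix$, where $d_i$ is the mean of $\tr e(w')$ on $Q_i$. The divergence of $(w''-w')\chi_{Q_i}$ has total mass zero, and so has its absolutely continuous part. Thus $g_{w''}(Q_i)=g_{w'}(Q_i)$.

Let $L''$ be $L'$ minus the interiors of the squares. Removing these interiors does not disconnect any component, so $L''$ drains $g_{w''}$. Also $w''\in W^{1,\infty}(\R^2\sm J'')$, where $J''$ is the finite union of segments formed by the boundaries $\partial Q_i$ and by the part of $J_k\cap X'$ outside the squares. By \eqref{small} and \eqref{Llength},
\begin{equation}\label{final}
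\ho(L'')\le\ho(K)+c\sigma,\qquad\ho(J''\sm L'')\le\ho(J_w\sm K)+c\sigma .
\end{equation}
The functions $w''$ and $w_k$ agree outside a set $O$, made of discs and squares, with $|O|\le c\sigma^2$. Moreover $\|e(w'')\|_{L^2(O)}\le c\|e(w_k)\|_{L^2(O)}$. Therefore, for $k$ large,
\[
\|e(w'')-e(w)\|_{L^2}\le c\sigma+c\|e(w)\|_{L^2(O)} .
\]
So $w''\to w$ in measure and $e(w'')\to e(w)$ in $L^2$ as $\sigma\to0$.

\smallskip
\emph{Step 5: a polygonal network.}
Let $C$ be a component of $L''$ that meets $J''$. Cover $C\cap J''$ by a finite union $S$ of closed segments, each meeting $C$, with $\ho(S\sm C)$ as small as we wish.

Starting from one component of $S$, attach the others one at a time by simple arcs in the continuum $C\cup S$, whose interiors miss $S$ and the previous arcs. Then replace each arc by a fine inscribed polygon that has among its vertices all the arc endpoints lying on it. We obtain a connected finite union of segments $\widehat C\supset C\cap J''$ with $\ho(\widehat C)\le\ho(C\cup S)$.

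Let $K''$ be the union of the sets $\widehat C$. Each measure $g_{w''}\mres C$ has nonnegative total mass and is carried by one component of $K''$, and $g_{w''}\ge0$ outside $L''$. So $(w'',J'',K'')$ is a polygonal triple, and \eqref{final} holds with $K''$ in place of $L''$. Letting $\sigma\to0$ concludes the proof.
\end{proof}

Let $(w,J,K)$ be a polygonal triple. On each component $C$ of $K$ define a function $b$ by
\[
b\,\ho\mres C:=(g_w^--\alpha_Cg_w^+)\mres C,
\]
with $\alpha_C\in[0,1]$ chosen so that $\int_Cb\dd\ho=0$. This is possible because $g_w(C)\ge0$. Subdivide $K$ into a finite graph with straight edges $E$, of unit tangent $t_E$, on each of which $b$ is Lipschitz. There are functions $q_E$ with $q_E'=b$ such that
\begin{equation}\label{T}
T:=\sum_Eq_E\,t_E\,\ho\mres E\qquad\text{satisfies}\qquad\Div T=b\,\ho\mres K,\qquad g_w+\Div T\ge0 .
\end{equation}
The constants of integration are found by imposing Kirchhoff's law along a spanning tree of each component. The next lemma realises the flow $T$ by sliding strips.

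\begin{lemma}\label{plug}
For every large $V$ there are a finite union $S_V$ of compact Lipschitz arcs and a field $h_V\in W^{1,\infty}(\R^2\sm(K\cup S_V);\R^2)$, supported in a $c/V$-neighbourhood of $K$, such that
\[
\Div h_V=\Div T,\qquad|e(h_V)|\le c\ \text{ a.e.},\qquad\ho(S_V)\le\ho(K)+c/V .
\]
The constant $c$ does not depend on $V$.
\end{lemma}

\begin{proof}
For an edge $E=[0,l]\times\{0\}$ with flux $q$, let
\[
h_E:=\big(V\operatorname{sign}q(x_1),\,q'(x_1)\big)\ \text{ on }\{0<x_1<l,\ 0<x_2<|q(x_1)|/V\},\qquad h_E:=0\ \text{ elsewhere}.
\]
In the half-strip above $E$ this field is $\nabla^\perp$ of the Lipschitz function $\operatorname{sign}(q)\,(|q|-Vx_2)^+$. Hence
\[
\Div h_E=q'\,\ho\mres E+q(0)\,\pi_0-q(l)\,\pi_l ,
\]
where $\pi_0$ and $\pi_l$ are the normalised length measures on the vertical segments of heights $|q(0)|/V$ and $|q(l)|/V$ at the ends of $E$. Also $|e(h_E)|\le|q''|$. The field jumps only on $E$, on these two segments, and on the graph of $|q|/V$, whose length is at most $l+c/V$.

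It remains to cancel the end terms. At a vertex $p$ they have the form $\sum_ic_i\pi_i$, with $\pi_i$ the normalised length on a segment $[p,p+d_i]$, and $\sum_ic_i=0$ by \eqref{T}. Choose $d$ of length $1/V$, not parallel to any $d_i$, and let $\pi$ be the normalised length on $[p,p+d]$. On the triangle with vertices $p$, $p+d$, $p+d_i$ there is a constant field, parallel to $d_i-d$, whose extension by zero has divergence $c_i(\pi-\pi_i)$. These fields together cancel $\sum_ic_i\pi_i$, and the triangles have total perimeter at most $c/V$. Let $h_V$ be the sum of the $h_E$ and of these corrections at all vertices.
\end{proof}

We pass to the phase field by mollification, as in \cite[Section~2.2]{CCF18}.

\begin{lemma}\label{rec}
Let $S\subset\Omega$ be a finite union of compact Lipschitz arcs, and let $w\in W^{1,\infty}(\R^2\sm S;\R^2)$ have compact support in $\Omega$. Assume either
\begin{itemize}
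\item[(a)] $\eta_\ve/\ve\to0$ and $g_w\ge0$, in which case we put $T=0$; or
\item[(b)] $\eta_\ve/\ve^3\to0$ and $g_w+\Div T\ge0$ for a measure $T$ as in \eqref{T} supported in $S$.
\end{itemize}
Then
\[
\Gamma\text{-}\limsup_{\ve\to0}D_\ve(u_0+w,1)\le\int_\Omega f(e(u_0+w))\dx+\ho(S).
\]
\end{lemma}

\begin{proof}
Put $n=1$ in case (a) and $n=3$ in case (b), and choose $\delta=\delta_\ve$ with $\eta_\ve\ll\delta^n\ll\ve^n$. Given $\sigma>0$, take a Lipschitz function $\zeta\colon[0,\infty)\to[0,1]$ with $\zeta(0)=0$, equal to $1$ for large arguments, such that $2\int_0^\infty\big[\frac14(1-\zeta)^2+|\zeta'|^2\big]\le1+\sigma$. With $\varrho_\delta\ge0$ a standard mollifier, set
\[
u_\ve:=u_0+\varrho_\delta*(w\Lt+T),\qquad v_\ve:=\zeta\Big(\frac{(\dist(\cdot,S)-\delta)^+}{\ve}\Big).
\]
For small $\ve$ these functions satisfy the boundary conditions, and $(u_\ve,v_\ve)\to(u_0+w,1)$ in measure. The Minkowski content of $S$ equals $\ho(S)$ \cite[3.2.39]{Fed} and $\delta\ll\ve$. So the usual computation bounds the upper limit of the last two terms of $D_\ve$ by $(1+\sigma)\ho(S)$.

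Outside $S_\delta:=\{\dist(\cdot,S)\le\delta\}$ we have $e(u_\ve)=e(u_0)+\varrho_\delta*e(w)$, which converges in $L^2$. In $S_\delta$ we have $v_\ve=0$ and
\[
\Div^-u_\ve\le|\Div u_0|+\varrho_\delta*|\tr e(w)| ,
\]
so $\int_{S_\delta}f^-(e(u_\ve))\dx\to0$. Finally, $|S_\delta|\le c\delta$, $|\nabla(\varrho_\delta*w)|\le c/\delta$ and $|\nabla(\varrho_\delta*T)|\le c/\delta^2$. Therefore
\[
\eta_\ve\int_{S_\delta}f^+(e(u_\ve))\dx\le c\,\eta_\ve\,\delta^{-n}\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The lower bounds are contained in Proposition~\ref{liminf}. Let $D''(u)$ be the $\Gamma$-$\limsup$ at $(u,1)$ and let $\ol G$ be the lower semicontinuous envelope of $G$. Both are lower semicontinuous.

Let $(w,J,K)$ be a polygonal triple and $u=u_0+w$. The functions $w+h_V$ have nonnegative opening measure, by \eqref{T}, and jump only on $J\cup K\cup S_V$. As $V\to\infty$ they converge to $w$ in measure, with strains converging in $L^2$. By Lemma~\ref{rec}(a),
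\begin{equation}\label{up2}
\max\{D''(u),\ol G(u)\}\le\int_\Omega f(e(u))\dx+S_2(J,K).
\end{equation}
If $\eta_\ve/\ve^3\to0$, Lemma~\ref{rec}(b) with $S=J\cup K$ gives
\begin{equation}\label{up1}
D''(u)\le\int_\Omega f(e(u))\dx+S_1(J,K).
\end{equation}
By Proposition~\ref{density}, both inequalities hold, with $J=J_{\bar u}$, whenever $\bar u\in SBD^2$ and $K$ drains $g_{\bar u}$. Taking $K=\emptyset$ gives in particular $D''\le G$.

Now let $u\in GSBD^2(\Omega)$ and $K\in\mathcal K(u)$, with $w$, $a_j$, $P_j$ as in Definition~\ref{def}. The bounded functions $w+\sum_{j\le N}a_j\chi_{P_j}$ converge to $\bar u$ in measure. They have the same strain as $\bar u$ and jump only on $J_{\bar u}\cup K$. By Remark~\ref{rem:rigid}, $K$ drains their opening measures. So \eqref{up2} and \eqref{up1} extend to $u$. We conclude that $D''\le F_2$ and $\ol G\le F_2$, and that $D''\le F_1$ in regime (i).

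This proves the chain of inequalities and the $\Gamma$-convergence in (i) and (ii). Choosing $\eta_\ve=\ve^2$ shows that $F_2$ is lower semicontinuous and that $F_2\le G$. Hence $F_2\le\ol G$, and (iii) follows.

Finally, in regime (i) quasi-minimisers have bounded energy, by comparison with $(u_0,1)$. Along a subsequence of any sequence $\ve_k\to0$, Proposition~\ref{liminf} yields $u$ with
\[
F_1(u)\le\lim_k\inf D_{\ve_k}\le\inf F_1 .
\]
This gives the remaining assertions in (i).
\end{proof}

We close with the two examples announced in the Introduction.

\begin{remark}[Nonlocality]\label{rem:nonlocal}
Let $\Omega$ be convex, $u_0=0$, and let $I_1,I_2\subset\Omega$ be disjoint closed segments. Take a bounded $u\in SBD^2$ with compact support in $\Omega$ that jumps exactly on $I_1\cup I_2$. Assume that $[u]\cdot\nu_u<0$ a.e.\ on $I_1$, that $[u]\cdot\nu_u>0$ a.e.\ on $I_2$, and that $g_u(\Omega)=0$.

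If $K$ drains $g_u$, then $g_u(C)=0$ for every channel and $g_u$ vanishes outside the channels. So each segment lies in a channel, and the two channels must coincide. A shortest connection between the segments is optimal, and therefore
\[
F_\theta(u)=\int_\Omega f(e(u))\dx+\theta\big(\ho(I_1)+\ho(I_2)+\dist(I_1,I_2)\big),\qquad G(u)=+\infty .
\]
\end{remark}

\begin{proposition}\label{gap}
Let $\Omega=(-1,1)^2$ and $u_0=tU$, where $U(x)=(x_1,-x_2)$. If $t$ is large enough, then $\min F_1\le8<\inf G$.
\end{proposition}

\begin{proof}
For $u=0$ we have $g_{\bar u}=t\,U\cdot\nu_{\partial\Omega}\,\ho\mres\partial\Omega$, with $\nu_{\partial\Omega}$ the outer normal. This measure has total mass zero, so $\partial\Omega$ drains it and $F_1(0)=8$.

Suppose that $G(u_t)\le8+o(1)$ along a sequence $t\to\infty$. Apply Theorem~\ref{comp} to $\bar u_t/t$, normalised as in Proposition~\ref{liminf} so that the limit $y$ vanishes in $A$. Since $e(y+U)=0$ in $\Omega$, Theorem~\ref{korn} shows that $y+U$ is piecewise rigid there. A rigid motion agrees with $U$ in at most one point of each side of the square. Hence $J_y$ contains almost all of $\partial\Omega$. As $\ho(J_y\cup\Sigma')\le8$, there is no other jump or interface. So there are rigid motions $a_t$ with $u_t/t-a_t\to0$ in measure in $\Omega$.

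Fix a norm on rigid motions and put $\lambda_t:=1+\|a_t\|$. Along a subsequence, $1/\lambda_t\to\alpha$ and $a_t/\lambda_t\to a$, with $\alpha+\|a\|=1$. Then
\[
\frac{\bar u_t}{t\lambda_t}\to w:=(a-\alpha U)\chi_\Omega\quad\text{in measure},
\]
and the strains converge in $L^2$. Theorem~\ref{main}(iii), with boundary datum $\alpha U$, gives $\inf S_2(J_w,K)\le8$, the infimum being over the sets $K$ that drain $g_w$.

On the other hand $\ho(J_w)=8$, and $g_w=(\alpha U-a)\cdot\nu_{\partial\Omega}\,\ho\mres\partial\Omega$ has total mass zero. It is not the zero measure. Otherwise $a$ would have constant normal component on each side and would thus be a translation; comparing opposite sides would give $\alpha=0$ and $a=0$. So $g_w$ has negative density on a set of positive length, which every draining $K$ must contain up to a null set. This forces $\inf S_2(J_w,K)>8$, a contradiction.
\end{proof}

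\end{document}
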